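# Diffusion in the planar Poisson Lorentz gas at every subcritical density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place unit discs, with overlaps allowed, at the points of a Poisson process in the plane, and let a particle move among them by the billiard law. We prove that at every fixed intensity for which the vacant set percolates, the rescaled trajectory of a particle in the unbounded component converges to a nondegenerate Brownian motion. The law is averaged over the discs. As an application, we show that the billiard flow is almost surely recurrent.

## 1. Introduction

Let $\omega$ be a Poisson process of intensity $\lambda>0$ in $\mathbb R^2$. Place a closed unit disc at each point of $\omega$, and let $Q$ be the complement of their union. There is a critical intensity $\lambda_c\in(0,\infty)$ such that $Q$ has an unbounded component exactly when $\lambda<\lambda_c$. This component is unique, and we denote it by $Q^\infty$. Let $X(t)$ be the position of a particle which starts at the origin in a uniformly distributed direction, moves at unit speed, and is reflected elastically by the discs. This is the *Poisson Lorentz gas*.

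**Definition 1.1** (Diffusion). The gas is *diffusive* if there exists $\sigma\in(0,\infty)$ such that, under the joint law of $\omega$ and the initial direction conditioned on $0\in Q^\infty$,
$$\big(s^{-1/2}X(st)\big)_{t\ge0}\Longrightarrow(\sigma \mathsf B(t))_{t\ge0}\qquad\text{as }s\to\infty$$
in $C([0,\infty),\mathbb R^2)$, where $\mathsf B$ is a standard planar Brownian motion.

Proving diffusion with the radius and intensity held fixed is a long-standing problem. Lutsko and Tóth [LT, Section 1] call it the "Holy Grail" of the subject, in either the annealed form above or the quenched form. Our main theorem settles the annealed problem in the plane.

**Theorem 1.2.** *The planar Poisson Lorentz gas is diffusive for every $\lambda\in(0,\lambda_c)$.*

It has the following consequence for individual configurations.

**Theorem 1.3.** *Let $\lambda\in(0,\lambda_c)$. For almost every $\omega$, almost every trajectory in $Q^\infty$ satisfies $\liminf_{t\to\infty}|X(t)-X(0)|=0$. In particular, the billiard flow is conservative.*

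**Remark 1.4.** The range of $\lambda$ is optimal, since all trajectories are bounded when $\lambda\ge\lambda_c$. We do not prove a quenched invariance principle, and our method does not cover higher dimensions.

For periodic scatterers with finite horizon, diffusion is due to Bunimovich–Sinai [BS], and recurrence to Conze [Con] and Schmidt [Sch]. Dolgopyat–Szász–Varjú [DSV] treated local perturbations of periodic configurations. Lenci [Len] proved that recurrence implies ergodicity for aperiodic gases with finite horizon and nondegenerate geometry; see also [CL].

For Poisson scatterers, Gallavotti [Gal], Spohn [Spo] and Boldrighini–Bunimovich–Sinai [BBS] identified the low-density limit over a bounded number of mean free times. Lutsko–Tóth [LT] obtained Brownian motion in dimension three by letting the density tend to zero as the time tends to infinity.

### On the proofs

We code the billiard by a reversible Markov chain whose states are pairs of discs, and record the displacement between consecutive states. The chain comes from a time-symmetric version of the regeneration constructions of Lalley [Lal] and Berbee [Ber]. It then remains to show that the displacement is square integrable and is not a limit of coboundaries.

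The obstacle is that overlapping discs form corners and arbitrarily narrow channels. The expansion estimate of De Simoi–Tóth [DT] allows corners, but its constants depend on the table. We use instead a Poincaré inequality, Theorem 4.2, which is a quantitative version of the transversality argument in the local ergodic theorem of Sinai and Chernov [Sin, SC]. It gives ergodicity, the second moment and nondegeneracy.

### Organization of the paper

Section 2 compares orbits that hit the same discs, and Section 3 describes the local product structure of the invariant measure. We prove the Poincaré inequality in Section 4 and apply it in Section 5. We construct the chain in Section 6, prove Theorem 1.2 in Section 7, and deduce Theorem 1.3 in Section 8.

## 2. Preliminaries

Fix $\lambda<\lambda_c$. Besides the facts about $\lambda_c$ stated above, we use the following result [MR, ATT]: for each fixed aspect ratio, the probability that $Q$ crosses a rectangle in the long direction tends to $1$ with its size.

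### 2.1. The collision map

We identify a disc with its center. Let $M$ be the set of collisions $x=(a,q,v)$, where $q$ lies on the boundary of the disc $a$ and on no other disc, and $v$ is an outgoing unit vector. The collision map $T$ preserves $d\mu=\langle v,q-a\rangle\,dq\,dv$. Let $M^\infty(S)$ denote the collisions on $\partial Q^\infty$ with $a\in S$.

Write $T^tx=(a_t,q_t,v_t)$, $n_t=q_t-a_t$ and $c_t=\langle v_t,n_t\rangle$. The sequence $(a_t)$ is the *itinerary*. *Flight $t$* is the segment $[q_t,q_{t+1}]$. Let $\tau_t$ be its length and $d_t$ its distance from the discs other than $a_t,a_{t+1}$. The flight is *regular* if $\tau_t,d_t,c_t,c_{t+1}>0$. Almost every orbit is bi-infinite and has only regular flights.

For a translation invariant function $F$, put
$$\bar\mu(F)=\mathbb E\int_{\{a\in[0,1]^2\}}F(\omega,x)\,d\mu(x).$$
This defines a finite measure on the space $Y$ of pairs $(\omega,x)$ modulo translations. By mass transport, it is invariant under $T$ and time reversal. Let $Y^\infty$ be the part corresponding to $Q^\infty$. Define
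$$m_t=\min(1,\tau_t,d_t)\min(c_t,c_{t+1}),\qquad \alpha_t=\min(1,\sqrt{\tau_t}),\qquad \mathsf A(x)=\sum_{t\in\mathbb Z}\frac{\Theta_t^{1/2}}{m_t},$$
where $\Theta_t$ is the product of $(1+\alpha_s)^{-1}$ over the flights between collisions $0$ and $t$.

**Lemma 2.1.** *We have $\bar\mu(m_0<\varepsilon)\le C\varepsilon$ and $\bar\mu(\mathsf A>K)\le CK^{-1/3}$.*

*Proof.* Given $(q_0,v_0)$, the length $\tau_0$ has an exponential tail. Using time reversal, we get $\int(1+\tau_0)(c_0^{-1}+c_1^{-1})\,d\bar\mu<\infty$. If $m_0<\varepsilon$, then $\min(1,\tau_0,d_0)<h$ for $h=\varepsilon/c_0$ or $h=\varepsilon/c_1$. By symmetry, consider the first choice. The event $h>1$ has measure $O(\varepsilon)$. For $h\le1$, the event $\tau_0<h$ requires a center in a region of area $O(h)$. The event $d_0<h$ requires a center in a region of area $O(h(1+\tau_0))$, and deleting that disc does not change the flight. The Mecke formula gives the first bound.

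If $\sum_{0\le s<k}\alpha_s\le\sqrt k$, then half the terms are at most $2/\sqrt k$. By invariance, this event has measure $O(1/k)$. Exclude it for $k=k_0,2k_0,4k_0,\dots$ in both time directions, and exclude the events $m_t<(k_0+|t|)^{-2}$. We have removed measure $O(1/k_0)$, and $\mathsf A\le Ck_0^3$ on the remainder. ∎

Call a regular orbit *tempered* if $\log m_t=o(|t|)$ and the forward and backward averages of $\log(1+\sqrt{c_t\tau_t})$ and $\log(1+2\tau_t)$ have positive limits. Almost every orbit is tempered, by Birkhoff's theorem.

### 2.2. Wave fronts

We recall standard formulas from [CM, Chapters 2–3]. An infinitesimal perturbation has a transversal displacement $w$ and an angle $u$. Up to a common sign, flights and collisions act by
$$(w,u)\mapsto(w+\tau u,u),\qquad (w,u)\mapsto(w,u+2w/c),\tag{2.1}$$
and the collision point moves by $|w|/c$. The entries of a product of these matrices are polynomials with nonnegative coefficients, of degree at most one in each $\tau_t$ and $1/c_t$. Changing these variables by factors $e^{\pm\eta_i}$ therefore changes the entries by a factor at most $e^{\sum\eta_i}$. We call this property *positivity*.

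The outgoing curvature $B=u/w$ and the expansion along a flight satisfy
$$B_{t+1}=\frac2{c_{t+1}}+\frac1{\tau_t+1/B_t},\qquad J_t=1+\tau_tB_t.\tag{2.2}$$
For a fixed itinerary on $[k,l]$, the endpoints are local coordinates. Starting (2.2) with $B_k=\infty$, we have
$$d\mu=\frac{c_kc_l\,dq_k\,dq_l}{\tau_k\prod_{k<t<l}J_t}.\tag{2.3}$$
Letting $k\to-\infty$ defines $B^u_t$ and $J_t^u$. Let $J^s_t$ be the corresponding factor for the same flight of the reversed orbit, and set $W_t=(J_t^uJ_t^s)^{-1/2}$.

### 2.3. Orbits with the same itinerary

A *weak orbit* with itinerary $(a_t)$ consists of points $q_t=a_t+n_t$, vectors $v_t$ and numbers $\tau_t,c_t\ge0$ such that $|n_t|,|v_t|\le1$ and
$$q_{t+1}-q_t=\tau_tv_t,\qquad v_t-v_{t-1}=2c_tn_t.$$
We require $|v_t|=1$ if $\tau_t>0$, and $|n_t|=1$ if $c_t>0$. These are the optimality conditions for minimizing $\sum|q_{t+1}-q_t|$ over points of the discs. Hence weak orbits exist for all finite itineraries and endpoints, and by compactness for all infinite itineraries. A weak orbit whose flights are all regular is a billiard orbit.

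Let $x$ be a regular orbit and $x'$ a weak orbit with the same itinerary on $[k,l]$. Write $\Delta$ for their differences, and put
$$\Phi_t=\langle\Delta q_t,\Delta v_{t-1}\rangle,\qquad\Phi_t^+=\langle\Delta q_t,\Delta v_t\rangle,$$
$$e_t^2=c_t|\Delta q_t|^2+\tfrac12\tau_t|\Delta v_t|^2+c_{t+1}|\Delta q_{t+1}|^2,\qquad\eta_t=e_t/m_t.$$
The next lemma is a finite-difference form of the classical monotonicity of $dq\cdot dv$.

**Lemma 2.2.**

1. *$\Phi_t^+-\Phi_t\ge c_t|\Delta q_t|^2$ and $\Phi_{t+1}-\Phi_t^+\ge\frac12\tau_t|\Delta v_t|^2$. Consequently,*
$$-4\prod_{k<s<t}(1+\sqrt{c_s\tau_s})^{-1}\le\Phi_t\le4\prod_{t\le s<l}(1+\sqrt{c_s\tau_s})^{-1}.\tag{2.4}$$
2. *If $\eta_{t-1},\eta_t,\eta_{t+1}\le1/10$, then flight $t$ of $x'$ is regular, and $|\log(\tau_t'/\tau_t)|+|\log(c_t'/c_t)|\le C(\eta_{t-1}+\eta_t)$.*
3. *If $\eta_t\le1/10$, then $\Phi_{t+1}-\Phi_t\ge\alpha_t|\Phi_t^+|$.*

*Proof.* We have
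$$\Phi^+_t-\Phi_t=\langle n-n',2cn-2c'n'\rangle\ge2c\langle\Delta q,n\rangle\ge c|\Delta q|^2.$$
Likewise, $\Phi_{t+1}-\Phi_t^+=\langle\tau v-\tau'v',v-v'\rangle\ge\frac12\tau|\Delta v|^2$. Thus $I=\Phi_{t+1}-\Phi_t$ is at least $\sqrt{2c\tau}\,|\Delta q||\Delta v|$. Together with $|\Phi|\le4$, this gives (2.4).

If $\eta_t\le1/10$, the endpoints of flight $t$ move by at most $\min(\tau_t,d_t)/10$, and $|\Delta v_t|\le0.15\min(c_t,c_{t+1})$. Part (2) follows, using $2c'_t=|v'_t-v'_{t-1}|$.

The component of $\Delta q$ perpendicular to $v$ has length at most $c|\Delta q|+\langle\Delta q,n\rangle$. The component of $\Delta v$ parallel to $v$ has length $|\Delta v|^2/2$. Therefore
$$|\Phi_t^+|\le1.1c|\Delta q||\Delta v|+0.15c\langle\Delta q,n\rangle\le(0.8\tau^{-1/2}+0.1)I\le I/\alpha_t.\qquad∎$$

**Lemma 2.3.** *Suppose both orbits are regular and $\eta_s\le1/10$ for $k\le s\le t$. For any initial curvatures $B_k,B_k'\in[2,\infty]$ and $t>k$,*
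$$\Big|\log\frac{B'_t}{B_t}\Big|+\Big|\log\frac{J'_t}{J_t}\Big|\le C\sum_{s=k}^t\eta_s+\frac C{m_k}\prod_{k<s<t}(1+2\tau_s)^{-1}.$$
*The last term can be omitted if $B_k=B'_k$.*

*Proof.* In logarithmic coordinates, (2.2) is $1$-Lipschitz in $\tau$ and $c$, and contracts $B\ge2$ by a factor at most $(1+2\tau)^{-1}$. Its image at the first step has diameter at most $1/\tau_k$. ∎

For two billiard trajectories with the same itinerary, choose points $p,p'$ on corresponding flights. Set $u=|\Delta v|$ and $w=\langle p-p',\Delta v\rangle/u$, with $w=0$ if $u=0$.

**Lemma 2.4.** *The quantity $w$ is nondecreasing as $p,p'$ move forward. During a flight, it increases by $u/2$ times the sum of the distances moved. While $w>0$, a collision increases $u$ by at least $c_tw$. While $w<0$, the quantity $u$ is nonincreasing.*

*Proof.* The assertion about flights is immediate. At a collision with signed angles $\varphi,\varphi'$, the value of $|w|$ on either side is $|\Delta q|\cos\frac{\varphi+\varphi'}2$, unless $u=0$ on that side. Apply Lemma 2.2(1) to $\Phi=wu$. ∎

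## 3. Exchanging pasts and futures

Fix $\omega$, and let $x,y$ be tempered orbits with $a_0(x)=a_0(y)$. Consider a weak orbit with the itinerary of $x$ for $t\le0$ and that of $y$ for $t\ge0$. By (2.4), it approaches $x$ exponentially in the past and $y$ exponentially in the future. If it is regular, then it is tempered and is the only weak orbit with its itinerary. We then denote it by $[x,y]$.

Let $\mathcal P$ be the set of pairs for which $[x,y]$ and $[y,x]$ exist. The map $\Psi(x,y)=([x,y],[y,x])$ is an involution of $\mathcal P$.

**Proposition 3.1.** *For measurable $E\subset\mathcal P$, we have $\mu^{\otimes2}(\Psi E)=\int_E\mathsf j\,d\mu^{\otimes2}$, where*
$$\mathsf j(x,y)=\prod_t\frac{J^u_t(x)J^u_t(y)}{J^u_t([x,y])J^u_t([y,x])}=\prod_t\frac{W_t([x,y])W_t([y,x])}{W_t(x)W_t(y)}.$$

*Proof.* Let $z_k$ be a weak orbit on $[-k,k]$ with the itinerary of $[x,y]$ and endpoints $q_{-k}(x),q_k(y)$. Compare it with $x$ on $[-k,0]$ and with $y$ on $[0,k]$. In each comparison, $\Phi$ vanishes at the common endpoint. Lemma 2.2 gives $\eta_t\le Ce^{-c|t|}$ uniformly in $k$, with constants depending on $x,y$. At each fixed time, $z_k\to[x,y]$ by (2.4). Thus $z_k$ is regular for large $k$.

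Define $\tilde z_k$ symmetrically, and put $\Psi_k(x,y)=(z_k,\tilde z_k)$. A regular segment is determined by its itinerary and endpoints, so $\Psi_k$ is injective. It permutes endpoint coordinates, so its Jacobian is the ratio of the densities (2.3).

By Lemma 2.3, each factor of this ratio converges, and its logarithm is $O(e^{-c|t|})$ uniformly in $k$. For this bound, start the comparison at $-k$ when $t<0$ and at $\lfloor t/2\rfloor$ when $t>0$. The Jacobian therefore converges to the first product. Time reversal gives the same limit with $J^s$, and taking the geometric mean gives the second product.

By the theorems of Lusin and Egorov, $\mathcal P$ is exhausted up to a null set by compact sets $E$ on which $\Psi$ is continuous and $\Psi_k\to\Psi$ uniformly. For such sets,
$$\int_E\mathsf j\,d\mu^{\otimes2}\le\liminf_k\mu^{\otimes2}(\Psi_kE)\le\mu^{\otimes2}(\Psi E).$$
This inequality extends to all measurable sets. It is an equality because $\Psi^2$ is the identity and $\mathsf j\circ\Psi=1/\mathsf j$. ∎

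**Lemma 3.2.** *Let $K$ be large, and suppose $\mathsf A(x),\mathsf A(y)\le K$. If $q_0$, $v_{-1}$ and $\log B_0^u$ differ between $x$ and $y$ by at most $\varepsilon\le K^{-5}$, then $(x,y)\in\mathcal P$ and $|\log\mathsf j|\le CK^2\varepsilon$.*

*Proof.* Let $z$ be a weak orbit with the mixed itinerary, and put $S=\Phi_0(x,z)-\Phi_0(y,z)$. Both $\Phi_0(x,z)$ and $-\Phi_0(y,z)$ are nonnegative by (2.4). Expanding and applying Lemma 2.2(1),
$$S=\langle q_0^y-q_0^x,v_{-1}^z-v_{-1}^x\rangle+\langle q_0^z-q_0^y,v_{-1}^y-v_{-1}^x\rangle\le C\varepsilon\sqrt{KS}.$$
Compare $z$ with $x$ in the past and with $y$ in the future. Induction with Lemma 2.2(3) gives $e_t\le CK\varepsilon\Theta_t^{1/2}$. Hence $\sum\eta_t\le CK^2\varepsilon$, and $z$ is regular.

By Lemma 2.3, $|\log(B_0^u(z)/B_0^u(y))|\le CK^2\varepsilon$. Positivity now compares the past and future products of $J^u_t(z)$ with those of $x$ and $y$, respectively, up to $e^{CK^2\varepsilon}$. The same argument applies to $[y,x]$. ∎

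## 4. A Poincaré inequality

### 4.1. Good points

Fix large constants $R$ and $N$, to be chosen in Lemma 6.1. We use the following terms.

- A pair of discs $(a,b)$ is *free* if $|a-b|\ge R/2$ and no other center lies within distance $3$ of $[a,b]$.
- Collision $t$ is *clean* if $|a_{t\pm1}-a_t|\ge R/2$ and $\angle a_{t-1}a_ta_{t+1}\le2\pi/3$. In that case $c_t\ge1/3$ and $\tau_{t-1},\tau_t\ge R/3$.
- There is a *marker with state $(a,b)$* at $t$ if $(a,b)$ is free and, for $|j|\le N$, the disc $a_{t+j}$ is $a$ for even $j$ and $b$ for odd $j$.
- Collision $t$ is *$n$-deep* if it carries a marker, collisions $t-n,\dots,t+n$ are clean, and consecutive discs among $a_{t-n-1},\dots,a_{t+n+1}$ form free pairs.

A *horseshoe* is a translate of the following configuration. There is exactly one center within distance $1$ of each point $(10i,0)$ and $(10i,R)$ with $0\le i\le R/1000$, and no other center in $B(0,2R)$.

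Every word alternating between the two rows is realized by regular orbits, with arbitrary endpoints in fixed arcs facing the opposite row. Indeed, the corresponding weak orbits have long unobstructed flights and turn at every disc. Each step offers at least $R/1000$ choices and has $J_t\le CR$. By (2.3), the $n$-deep collisions in a horseshoe have measure at least $c_{R,N}C_0^{-2n}$, where $C_0>1$ is absolute. These orbits lie in a single component of $Q$.

For a large parameter $L$, set
$$n=\Big\lfloor\frac{\log L}{400\log C_0}\Big\rfloor,\qquad\rho=(\log L)^{11/10},\qquad\ell=(\log\rho)^2,\qquad\beta=\rho^{-3/5}.$$
From now on, *deep* means $n$-deep. The deep collisions in a horseshoe have measure at least $L^{-1/100}$. We write $A\lesssim A'$ if $A\le\rho^CA'$ for large $L$, with $C$ absolute.

**Definition 4.1** (Good point). A point $z$ is *good* if the following hold in $B(z,20\rho)$.

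- **(G1)** There are at most $\rho^3$ centers, and every segment of length $\ell$ passes within $1/2$ of a center.
- **(G2)** Distances between centers differ from both $0$ and $2$ by at least $\rho^{-3}$. No ball of radius $\rho^{-3}$ meets three boundary circles.
- **(G3)** If three circles meet $B(y,\rho^{-3/2})$, then the directions from their centers to $y$ make pairwise angles in $[\beta,\pi-\beta]$, and no fourth circle meets $B(y,\beta)$.
- **(G4)** There is a circuit of $Q$ surrounding $z$ in $B(z,2\rho)\setminus B(z,3\rho/2)$. There is also a horseshoe in $B(z,\rho/10)$ whose component reaches $\partial B(z,3\rho)$.

The first three conditions fail with probabilities $o(1)$, $O(\rho^{-1})$ and $O(\rho^2\rho^{-3/2}\beta)=o(1)$, by union bounds. The circuit exists with probability tending to $1$, by rectangle crossings. Resampling a bounded region shows that a horseshoe occurs in $Q^\infty$ with positive probability. Ergodicity of $\omega$ then supplies the rest of (G4).

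Let $\mathcal G_j$ be the set of $z$ such that all points within distance $20j\rho$ of $z$ are good. The same arguments show that $\mathbb P(z\in\mathcal G_j)\to1$ for fixed $j$. This event depends only on the discs within distance $O(\rho)$.

**Theorem 4.2.** *Fix $p\ge1$, and let $L$ be sufficiently large. Let $z$ be good. Let $f,f'$ be $[0,1]$-valued functions of the past itinerary $(a_t)_{t\le0}$ and the future itinerary $(a_t)_{t\ge0}$, respectively. Put*
$$\mathcal E=L^{-p}+\int_{M^\infty(B(z,10\rho))}\big(|f-f'|+|f\circ T-f|+\mathbf 1_{\mathsf A>L^p}\big)\,d\mu.$$
*Then*
$$\inf_{c\in[0,1]}\int_{M^\infty(B(z,\rho))}|f-c|\,d\mu\le L^{1/100}\mathcal E.$$

For the rest of this section, we work in $Q^\infty$ near $z$. Set $K=\rho^\kappa$, where $\kappa$ will be large in terms of $p$. The exponents implicit in $\lesssim$ do not depend on $\kappa$.

### 4.2. Stations and singularities

Call a flight *short* if $\tau\le\rho^{-10}$, and *long* otherwise. By (G2), a run of short flights stays within $O(\rho^{-7})$ of one corner and alternates between two discs. The signed angle of incidence changes monotonically by at least $c\rho^{-3}$ at each step. Hence the run has at most $C_1\rho^3$ collisions.

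Put $r=\rho^{-27}$. A *station* is a point $q\in r\mathbb Z^2$ with $B(q,10r)\subset Q^\infty$. The part of a flight within distance $\varepsilon$ of a given disc has length $O(\sqrt\varepsilon)$. By (G1), every long flight therefore passes within $r$ of a station. We assign one such station to it.

The *chart* of $q$ consists of the flights passing within $3r$ of $q$. Its coordinates are the direction $\theta$ and the signed distance $h$ from $q$, and $d\mu=d\theta\,dh$.

Let $S_q^+$ consist of the lines in this chart whose forward trajectories reach a corner or a tangency after at most $C_1\rho^3$ collisions involving at most two discs. Divide $S_q^+$ according to the itinerary, the corner or the circle and side of tangency, and an interval of directions of length at most $1$. There are $\lesssim1$ pieces.

For two trajectories in the same piece, $w=0$ at the singular points. Lemma 2.4 gives $ru\le-w\lesssim u$ at the station. There $w=\operatorname{sgn}(\Delta\theta)\Delta h\cos(\Delta\theta/2)$. Thus each piece lies on a decreasing graph with
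$$\rho^{-C}\le|\Delta h/\Delta\theta|\le\rho^C.\tag{4.1}$$
Time reversal defines $S_q^-$, whose pieces lie on increasing graphs.

The *forward range* of a point in a chart ends at the first long flight $k$ with $\sum_{0<t<k}\alpha_t\ge100\log K$. It contains $\lesssim1$ collisions and has length at most $\ell^2$. The point is *forward $\varepsilon$-safe* if its distance from $S^+$ exceeds $\varepsilon$ in the initial chart and at every assigned station in this range. We use the corresponding terms backward in time.

**Lemma 4.3.** *The points within $\varepsilon$ of $S_q^+$ that are not backward $\varepsilon$-safe have measure at most $L^{o(1)}\varepsilon^2$.*

*Proof.* Fix the itinerary from an earlier station $q'$ to $q$, and pieces of $S_{q'}^-$ and $S_q^+$. Consider two trajectories within $\varepsilon$ of both pieces. By (4.1), they satisfy $w\ge-\rho^C\varepsilon$ at $q'$, and $w\le\rho^C\varepsilon-\rho^{-C}|x-y|$ at $q$. Since $w$ is nondecreasing, $|x-y|\lesssim\varepsilon$. It remains to count the itineraries in a range.

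Call $t$ a *switch* if $a_{t+1}\ne a_{t-1}$. A range has $O(\rho^{3/4}\log K)$ flights longer than $\rho^{-3/2}$. We claim that each intervening run has at most four switches.

A switch within such a run gives three circles as in (G3). Consecutive collision points must lie near a crossing of two of them. The whole run therefore stays within $O(\rho^{-3/2}/\beta)=o(\beta)$ of the switch, and the three normals are constant up to $o(\beta)$.

If these normals positively spanned the plane, the three discs would cover a small circle surrounding the run. This is impossible in $Q^\infty$. Hence there is a unit vector $e$ with $\langle n,e\rangle\ge c\beta$ and $|\langle n,e^\perp\rangle|\ge c\beta$ for all three normals.

Each collision increases $\langle v,e\rangle$, so the $e$-coordinate of the particle is convex in time. Locally the circles are graphs over the $e$-axis, and two of them bound $Q$ from the same side. These two cross once, and only one can be hit on each side of the crossing. The run thus splits into at most three intervals, each involving two discs. This proves the claim.

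An itinerary is determined by its length, its first two discs, and the times and discs of its switches. Their number is at most
$$\exp(C\rho^{3/4}\log K\log\rho)\le\exp((\log L)^{0.9})=L^{o(1)}.\qquad∎$$

### 4.3. Stable curves

Let $\theta_k$ be the direction of flight $k\ge1$. A *stable curve of order $k$* is a level curve of $\theta_k$ among the lines with a fixed itinerary. Its tangent vector has $u=0$ on flight $k$. By (2.1), $|w|$ and $|u|$ are nonincreasing until then, and the curve is a decreasing graph satisfying (4.1). Put $U=|\partial\theta_k/\partial h|$, so that
$$d\mu=U^{-1}d\theta\,d\theta_k.\tag{4.2}$$
Unstable curves are defined by time reversal.

**Lemma 4.4.** *Let $k\ge1$ be a long flight in the forward range of $x$. Suppose that $x$ is at distance more than $\varepsilon$ from $S^+$ at every preceding station, where $\varepsilon\le r/2$. Then its stable curve of order $k$ extends for length $\gtrsim\varepsilon$ on both sides, and $U$ varies there by a factor at most $2$. If $k$ ends the range, then $T^k$ contracts this curve by a factor at least $K^{20}$.*

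*Proof.* The images of the curve do not grow in length. An endpoint within distance $\varepsilon/4$ would therefore put $x$ within $\varepsilon$ of $S^+$ at the last station before the singularity.

Around each point of this curve, and at each preceding station, the parallel beam of half-width $\varepsilon/2$ avoids $S^+$. It keeps its itinerary until the next station. Across this beam, the sine of each angle of incidence is monotone, with derivative at least $1$ in absolute value. Hence $c_t^2\ge\varepsilon/2$ on the curve.

Per unit length of the curve, $\tau_t$ now varies by $\lesssim\varepsilon^{-1/2}$ and $\log c_t$ by $\lesssim\varepsilon^{-1}$. From (2.1),
$$\Big|\frac{\partial\log U}{\partial\log c_t}\Big|\le1,\qquad\Big|\frac{\partial\log U}{\partial\tau_t}\Big|\le\sum_s\frac2{c_s}\lesssim\varepsilon^{-1/2}.\tag{4.3}$$
Thus $\log U$ has derivative $\lesssim1/\varepsilon$, which proves the distortion bound.

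Backward along $x$, the product $|wu|$ grows by at least $1+\alpha_t$ at each step, and $|u|\le|w|/r$ in the initial chart. This gives contraction $\gtrsim K^{25}$ at $x$. By (4.2) and area preservation, the contraction is comparable to $U$ up to $\rho^{\pm C}$. The last assertion follows. ∎

**Lemma 4.5.** *Let $\delta\le K^{-30}$, and let $x$ be forward $K^{20}\delta$-safe. In a ball of radius $\lesssim K^3\delta$ about $x$, consider the stable curves of the forward $K^{20}\delta$-safe points, each taken to the end of its range. Their slopes differ by $\lesssim K^{-3}$.*

*Proof.* Follow the ball until the first flight or collision after which the derivative $\mathsf M$ has norm greater than $K^3$ somewhere. By Lemma 4.4, this occurs within all the ranges concerned.

Before this step, the images have diameter $\lesssim K^6\delta$. They avoid $S^+$ and share one itinerary, with $c_t^2\gtrsim K^{20}\delta$ as above. The estimates (4.3) show that $\mathsf M$ varies over the ball by $\lesssim K^{-14}\|\mathsf M\|$.

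A tangent vector $(w,u)=(b,1)$ to one of the curves has image of norm $\lesssim1$. Subtracting two such vectors gives
$$|b-b'|\,|\mathsf M(1,0)|\lesssim1+K^{-14}\|\mathsf M\|.$$
Finally, $|\mathsf M(1,0)|\gtrsim\|\mathsf M\|\gtrsim K^3$, by (2.1) and the bound $\tau\le\ell$ on the first flight. ∎

We need one change of variables. Suppose $|x-y|\le\delta$, and that a stable curve through $x$ and an unstable curve through $y$, of fixed orders $k,k'$, extend for length $\rho^C\delta$ with distortion at most $2$. For a sufficiently large absolute $C$, they meet at a point $x*y$ within distance $\lesssim\delta$. Using $\theta_k,\theta_{-k'}$ as coordinates at that point, (4.1) and (4.2) give
$$d\mu(x)\,d\mu(y)\lesssim d\theta(x)\,d\theta(y)\,d\mu(x*y).$$
Integrating over such pairs, we obtain for every $G\ge0$
$$\delta^{-2}\iint G(x*y)\,d\mu(x)\,d\mu(y)\lesssim\int G\,d\mu.\tag{4.4}$$

### 4.4. Proof of Theorem 4.2

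By integrating over level sets, we may assume that $f,f'$ are indicators. Let $o_\delta(x)$ be the average of $|f(x)-f(y)|$ over $|y-x|\le\delta$ in a chart. For $0\le j\le4\log L$, define
$$\Omega_j(\delta)=\sum_{q\in B(z,3\rho+j\ell^2)}\ \int_{|h|\le r(1+j/(4\log L))}o_\delta\,d\mu,$$
where the sum is over stations. The index $j$ absorbs small enlargements of the domains.

We take $\delta\le K^{-30}$ and use two elementary facts. If $|x-y|\le\delta/2$, then $|f(x)-f(y)|\le C(o_\delta(x)+o_\delta(y))$. Subdividing translations gives $\Omega_j(\rho^C\delta)\lesssim\Omega_{j+1}(\delta)$.

*Step 1: small scales.* We claim that
$$\Omega_j(\delta)\lesssim\mathcal E\qquad\text{for }\delta\le L^{-3p}.\tag{4.5}$$
Suppose $\mathsf A(x)\le L^p$. Compare $x$ with a point at distance $\lesssim\delta$ on its stable curve of any order $k$. The form $\Phi$ vanishes on flight $k$, is nonpositive before it, and initially has size $\lesssim\delta^2$. Lemma 2.2 gives $\sum\eta_t\lesssim\delta L^p$. The curve therefore extends as far as (4.4) requires, and positivity bounds its distortion, uniformly in $k$. The same holds for unstable curves.

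Approximate $f,f'$ in $L^1$ by functions of finite itineraries. For sufficiently large orders, we have $f'(x)=f'(x*y)$ and $f(y)=f(x*y)$. Thus
$$|f(x)-f(y)|\le|f-f'|(x)+|f-f'|(x*y).$$
Integrate using (4.4) and pass to the limit. The pairs with $\mathsf A>L^p$ at either point contribute $\lesssim\mathcal E$. This proves (4.5).

*Step 2: reduction to the singularities.* Let $|x-y|\le\delta$. Follow $x$ until it is first within $K\delta$ of $S^+$ at a station, or until its range ends. Do the same backward for $y$.

If both stopping times are nonzero, Lemma 4.4 gives a point $x*y$. Push $x$ and $x*y$ forward to the stopping time, and push $y$ and $x*y$ backward. Each resulting pair either has distance at most $\delta/(2K)$, or has distance $\lesssim\delta$ and lies within $2K\delta$ of $S^\pm$.

Moving the points changes $f$ by sums of values of $|f\circ T-f|$. There are $\lesssim1$ stopping times and stations. By (4.4),
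$$\Omega_j(\delta)\lesssim\Omega_{j+1}(\delta/K)+\mathcal E+\sum_{q,\pm}\int_{\operatorname{dist}(x,S_q^\pm)\le2K\delta}o_{\delta'}\,d\mu,\tag{4.6}$$
where $\delta\le\delta'\lesssim\delta$, and the last integrals are over the domain of $\Omega_{j+1}$. They also account for pairs with a zero stopping time.

*Step 3: crossing a singularity.* By symmetry, consider $S_q^+$. Let $x$ belong to the strip in (4.6), and let $|x-y|\le\delta'$. By Lemma 4.3, pairs in which either point is not backward $K^{20}\delta$-safe contribute at most $L^{o(1)}\delta^2$.

For the other pairs, move $x,y$ along their full-range unstable curves, increasing $\theta$ by $s\in[0,K^3\delta]$. Call the new points $x_s,y_s$. Lemma 4.5 gives $|x_s-y_s|\lesssim\delta$. For some $\delta''\lesssim\delta$, we therefore have
$$|f(x)-f(y)|\le|f(x)-f(x_s)|+|f(y)-f(y_s)|+Co_{\delta''}(x_s)+Co_{\delta''}(y_s).$$

For a fixed order, $x\mapsto x_s$ is injective and has Jacobian in $[1/2,2]$, by (4.2). Pulling back and using Lemma 4.4 bounds the contribution of the first two terms by $\lesssim\Omega_{j+2}(\delta/K)+\mathcal E$.

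Now average over $s$. An unstable curve spends length $\lesssim K\delta$ in the strip, by (4.1). The averaged distributions of $x_s$ and $y_s$ thus have density $\lesssim K^{-2}$. The last two terms contribute $\lesssim K^{-2}\Omega_{j+3}(\delta)$.

*Step 4: iteration.* We have shown that, for some $b=\rho^C$,
$$\Omega_j(\delta)\le b\big(\Omega_{j+3}(\delta/K)+K^{-2}\Omega_{j+3}(\delta)+\mathcal E+L^{o(1)}\delta^2\big).$$
Iterate $\lfloor\log L\rfloor$ times, stopping each branch when (4.5) applies. A branch takes the first term at most $i_0=\lceil3p\log L/\log K\rceil$ times. Branches taking the first term $i$ times and the second $l$ times have total coefficient at most $(2b)^i(2b/K^2)^l$.

The sum of these coefficients is $O((2b)^{i_0})=L^{O(p/\kappa)}$. The unfinished branches contribute less than $L^{-p}$, since $\Omega_j\lesssim1$. For $\kappa$ large, it follows that
$$\Omega_0(\delta)\le L^{1/400}(\mathcal E+\delta^2).$$

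If $\mathcal E>K^{-60}$, the theorem is trivial. Otherwise take $\delta=\sqrt{\mathcal E}$, and mollify $f$ at scale $\delta$ in a chart. By the coarea formula, some level set has perimeter $O(\Omega_0/\delta)$ and differs from $\{f=1\}$ by measure $O(\Omega_0)$. The relative isoperimetric inequality shows that, on $\{|h|\le r\}$, the function $f$ differs from a constant on a set of measure
$$\lesssim\Omega_0+(\Omega_0/\delta)^2\lesssim L^{1/200}\mathcal E.$$

By (G4), the stations in $B(z,3\rho/2)$ are connected within $Q\cap B(z,2\rho)$. By (G2), there is a continuous vector field of size $O(\rho^3)$ that increases, at unit rate, the distance from every disc within $\rho^{-10}$. Flowing for time $20r$ gives connecting paths with clearance $20r$.

We obtain chains of $\lesssim1$ stations in which consecutive charts share flights of measure $\gtrsim1$. The constants can therefore be taken equal, at a cost $\lesssim1$. Finally, every collision reaches a station within $\lesssim1$ steps. The term $|f\circ T-f|$ in $\mathcal E$ extends the estimate to all collisions. ∎

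## 5. Ergodicity and deep collisions

**Corollary 5.1.** *The map $T$ is ergodic on $(Y^\infty,\bar\mu)$.*

*Proof.* By (2.4), almost every orbit is determined by its itinerary. Approximating by functions of finitely many symbols and shifting shows that an invariant indicator $f$ is measurable with respect to both the past and the future.

Apply Theorem 4.2 with $f'=f$ and $p=6$, and let $L\to\infty$. By Lemma 2.1, $f$ is almost surely constant on $M^\infty(\mathbb R^2)$. This constant is a translation invariant function of $\omega$, so it is deterministic. ∎

Write $E_I$ for conditional expectation under $\bar\mu$, given $\omega$ and the itinerary on an interval $I\ni0$. Fix an integer $H$ with $n+2\le H\lesssim1$ such that $H-1$ collisions, starting at a good point, take time at least $\rho$.

**Lemma 5.2.** *Let $-H\le s\le-H+1$ and $0\le t\le H$. Let $|g|\le1$ depend only on $\omega$ and the itinerary on $[s,t+1]$, and vanish unless $a_0\in\mathcal G_0$. For every $p$ and all large $L$,*
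$$\|E_{(-\infty,t]}g-E_{[s,t]}g\|_1\le L^{-p}.$$

*Proof.* By (G1), a trajectory turns by at least $1/(2\ell)$ during time $\ell$. Lemma 2.4 then shows that, for two orbits with a common itinerary, a positive value of $w$ doubles within time $O(\ell)$. A negative value does the same backward. If the itineraries agree for time $\rho/5$ on both sides of a collision, then $|\Phi|\le Ce^{-c\rho/\ell}$ there. This is smaller than every power of $L$.

Discard the orbits with $\mathsf A(T^kx)>L^{4p}$ for some $|k|\le H$. Their measure is $o(L^{-p})$. In a cylinder $\mathcal C$ over $[s,t]$, choose a remaining orbit, if there is one, and a collision about time $\rho/2$ before $0$.

Lemmas 2.2 and 2.3 verify the hypotheses of Lemma 3.2 at that collision for all remaining pairs in $\mathcal C$. Their exchange therefore has Jacobian $1+o(L^{-p})$.

If $|g'|\le1$ depends on the itinerary on $(-\infty,t]$, then $g'(x)g(y)=(g'g)([x,y])$. Integrate over $\mathcal C\times\mathcal C$ and apply Proposition 3.1. The covariance of $g,g'$ on $\mathcal C$ is bounded by $o(L^{-p})$ plus a constant times the discarded fraction of $\mathcal C$. Summing over cylinders proves the lemma. ∎

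Let $Z_L$ be the set of points of $Y^\infty$ with an initial orbit segment that has at most $L^{10}$ collisions, none of them deep, and at least $L^{1/4}$ of them at discs in $\mathcal G_{10}$.

**Proposition 5.3.** *For large $L$, we have $\bar\mu(Z_L)\le L^{-100}$.*

*Proof.* Suppose $\pi=\bar\mu(Z_L)>L^{-100}$. Let $k(x)$ be the number of collisions in the shortest such segment. Define $0\le F\le L^{10}$ by
$$\int Fg\,d\bar\mu=\int_{Z_L}\sum_{0\le i<k(x)}g(T^ix)\,d\bar\mu.$$
Then $\|F\circ T-F\|_1\le2\pi$, and $F$ vanishes at deep collisions. Put $\nu_j=\int_{a_0\in\mathcal G_j}F\,d\bar\mu$. For $j\le10$, we have $\pi L^{1/4}\le\nu_j\le\pi L^{10}$.

For $s,t$ as in Lemma 5.2, we claim that
$$\int_{a_0\in\mathcal G_j}|E_{[s,t+1]}F-E_{[s,t]}F|\,d\bar\mu\le2\log L\sqrt{\pi\nu_j}.\tag{5.1}$$
The left side equals $\int F(g-E_{[s,t]}g)\,d\bar\mu$ for a suitable sign function $g$ supported on $\{a_0\in\mathcal G_j\}$. By Lemma 5.2, we may replace the second factor by $d=g-E_{(-\infty,t]}g$, with negligible error.

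The functions $d\circ T^i$ are martingale differences bounded by $2$. They vanish outside the predictable events $a_i\in\mathcal G_j$. Apply Azuma's inequality, with time counted by these visits. Outside a set of measure $CL^{10}e^{-(\log L)^2/8}$, each partial sum up to time $L^{10}$ is bounded by $\log L$ times the square root of the number of visits. Cauchy–Schwarz on $Z_L$ gives (5.1).

The time-reversed estimate follows by summing backward from the ends of the segments. Set $f=E_{[-H,0]}F$ and $f'=E_{[0,H]}F$. Adding symbols one at a time, and using $\|F\circ T-F\|_1\le2\pi$, we obtain
$$\int_{a_0\in\mathcal G_j}\big(|f-f'|+|f\circ T-f|+|f-E_{[-H,H]}F|\big)\,d\bar\mu\lesssim\sqrt{\pi\nu_j}.$$

Apply Theorem 4.2 to $L^{-10}f,L^{-10}f'$ with $p=1000$, at each $z$ with $B(z,10\rho)\subset\mathcal G_j$. If $M^\infty(B(z,\rho))$ is nonempty, then by (G4) it contains deep collisions of measure at least $L^{-1/100}$. The function $E_{[-H,H]}F$ vanishes on them. We may therefore take the constant in Theorem 4.2 to be zero, losing a further factor $\lesssim L^{1/100}$.

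Averaging over $z$ gives $\nu_{j+1}\le L^{3/100}\sqrt{\pi\nu_j}$. Ten iterations give $\nu_{10}\le\pi L^{1/10}$, a contradiction. ∎

We also record two consequences of percolation. Squares of side $\rho$ contained in $\mathcal G_{11}$ form a finitely dependent process whose density tends to $1$. It dominates independent site percolation with parameter tending to $1$ [LSS]. By the Peierls argument, the following hold with probability at least $1-e^{-\sqrt L}$, for any fixed $z$.

- **(P1)** Every trajectory segment starting in $B(z,10L)$ and having diameter at least $L$ has at least $L^{3/4}$ collisions at discs in $\mathcal G_{10}$.
- **(P2)** The set $\mathcal G_{11}$ contains a circuit surrounding $z$ in $B(z,L)\setminus B(z,L/2)$, and a path from $B(z,L/8)$ to $\partial B(z,8L)$.

For (P1), the segment meets at least $cL/\rho$ such squares, and has a collision within distance $\ell$ of each.

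## 6. Coding by a reversible Markov chain

### 6.1. Marks and cuts

By Corollary 5.1, almost every orbit in $Q^\infty$ has infinitely many clean collisions in both directions. Let $I_t(k)$ be the smallest interval containing $k$ clean collisions on each side of flight $t$, together with their neighbors.

If every weak orbit with the itinerary of $x$ on $I_t(k)$ is regular at flight $t$, let $W_t^k(x)$ be the infimum of $W_t$ over the regular orbits sharing that finite itinerary. Otherwise set $W_t^k(x)=0$. These numbers increase with $k$ and are at most $W_t(x)$. They are measurable in the completed $\sigma$-algebra.

Given $x$, choose independent *marks* $k_t\in\mathbb N\cup\{\infty\}$ with
$$\mathbb P(k_t\le k\mid x)=W^k_t(x)/W_t(x),$$
and put $I_t(\infty)=\mathbb Z$. The construction commutes with $T$, translations and time reversal. We keep the notation $\mu,\bar\mu$ for the marked measures. The marked system on $Y^\infty$ is ergodic, being a factor of the product of an ergodic system and a Bernoulli shift.

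Flight $t$ *fits at $s$* if $I_t(k_t)\subset[s-N,\infty)$ in the case $t\ge s$, and $I_t(k_t)\subset(-\infty,s+N]$ in the case $t<s$. A *cut* is a marker at which every flight fits.

**Lemma 6.1.** *The constants $R,N$ can be chosen so that, for large $L$, there is a set $\mathcal B_L$ of measure at most $L^{-100}$ with the following property. A deep collision outside $\mathcal B_L$ is a cut with conditional probability at least $3/4$. Moreover, the probability that some flight with $|t|\ge n$ fails to fit there is at most $L^{-100}$.*

*Proof.* Enumerate the clean collisions as $t_j$, with $t_0=0$. Let *stretch $j$* consist of the flights $t_j\le t<t_{j+1}$. Let $D_j$ be the maximum of their number and their values of $1/m_t$. Kac's formula and Lemma 2.1 give $\bar\mu(D_j>D)\le C/D$.

Put $\gamma=1/1000$, and let $\mathcal B_L$ be the event that $D_j>R^{\gamma|j|}$ for some $|j|\ge n$. Its measure is $O(R^{-\gamma n})$. Since $C_0$ is absolute, this is at most $L^{-100}$ when $R$ is large.

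At a deep collision outside $\mathcal B_L$, we have $D_j\le3R^{\gamma|j|}$ for all $j$. A flight $t$ in stretch $j$ fits whenever $k_t\le k:=|j|+N-1$.

Compare $x$ with any weak orbit on $I_t(k)$. Each clean collision contributes a factor at most $R^{-1/3}$ to (2.4) and to Lemma 2.3. For large $N$, in the stretches $i$ with $|i-j|\le k/2+1$, we thus have $e_s\le R^{-k/13}$ and $D_i\le R^{3\gamma k}$. Hence
$$\sum_s\eta_s\le(k+5)R^{6\gamma k-k/13}.$$
Lemma 2.2 shows that flight $t$ is regular. Applying Lemma 2.3 in both time directions gives
$$\sum_{t\text{ in stretch }j}(1-W_t^k/W_t)\le R^{-k/16}.$$
Sum over all $j$, or over $|j|\ge n$. ∎

Since deep collisions have $\bar\mu$-measure at least $cL^{-1/100}$ in $Y^\infty$, cuts have positive measure. Almost every marked orbit therefore has infinitely many cuts in both directions.

### 6.2. The chain

Fix $\omega$. For states $i,j$, let $\mathsf c(i,j)$ be the measure of the marked orbits with a cut of state $i$ at $0$ whose next cut has state $j$.

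**Proposition 6.2.** *The successive cut states form a Markov chain with transition probabilities proportional to $\mathsf c(i,j)$. Moreover, $\mathsf c(i,j)=\mathsf c(j,i)$.*

*Proof.* Consider orbits with a marker of state $i$ at $0$. Let $k_t^*$ be the largest mark for which flight $t$ fits. The conditional probability of a cut is
$$\chi(x)=\prod_t W_t^{k_t^*}(x)/W_t(x).$$
For $t\ge0$, the number $k_t^*$ and all $W_t^k$ with $k\le k_t^*$ depend only on the future itinerary. For $t<0$, they depend only on the past.

If $\chi(x)\chi(y)>0$, all these numerators are positive. Every flight of either mixed weak orbit is then regular, so $(x,y)\in\mathcal P$. The exchange permutes the numerators, which gives
$$\chi(x)\chi(y)=\chi([x,y])\chi([y,x])\,\mathsf j(x,y).$$
By Proposition 3.1, $(\chi\mu)^{\otimes2}$ is invariant under exchanging futures. Thus, given a cut of state $i$, the past and future itineraries are independent.

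Conditionally on the cut and the orbit, the marks are independent, with distribution functions $W_t^k/W_t^{k_t^*}$. The marked past and marked future are therefore also independent. Given the cut at $0$, later cuts are determined by the marked future, and earlier cuts by the marked past. This is the Markov property.

A marker is a palindrome, so time reversal preserves cuts and their states. This gives the symmetry. ∎

Let $\xi_k$ be the configuration $\omega$ together with the $k$th cut state $(a,b)$, translated so that $a=0$. Under $\bar\mu$ conditioned on a cut in $Y^\infty$, the chain $(\xi_k)$ is stationary, ergodic and, by mass transport, reversible. Since $\omega$ has no translational symmetry, the displacement between successive cut discs is an antisymmetric function $V(\xi_0,\xi_1)$.

**Proposition 6.3.** *The diameter $D$ of the trajectory between consecutive cuts satisfies $\mathbb P(D>L)=O(L^{-3})$. In particular, $V\in L^2$.*

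*Proof.* By Kac's formula, the segment has more than $L^3$ collisions with probability $O(L^{-3})$. Outside an event of probability $O(L^{-90})$, (P1) holds and the first $L^3$ collisions avoid $Z_L\cup\mathcal B_L$. We may also assume that, at each deep one, all flights at least $n$ steps away fit.

If $D>L$, the segment then contains at least $L^{1/3}$ deep collisions separated by more than $2n$ steps. Choose the first such collisions, using only the unmarked orbit. At each, the nearby flights all fit with probability at least $3/4$, and these events are independent. Any success would be a cut inside the segment. The remaining probability is $O(4^{-L^{1/3}})$. ∎

## 7. Diffusion

We first recall the martingale approximation of [KV, DFGW], using the forward–backward decomposition of [LZ]. Write $V=V_0+V_1$, where $V_1$ is the orthogonal projection onto the closure of the gradients $u(\xi_1)-u(\xi_0)$ with $u$ bounded.

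**Lemma 7.1.** *The variables $V_0(\xi_k,\xi_{k+1})$ are martingale differences, and*
$$\mathbb E\max_{l\le k}\Big|\sum_{j<l}V_1(\xi_j,\xi_{j+1})\Big|^2=o(k).$$

*Proof.* Antisymmetry and orthogonality to gradients give $\mathbb E(V_0\mid\xi_0)=0$.

For an antisymmetric $G\in L^2$, put $g(\xi_0)=\mathbb E(G\mid\xi_0)$. The variables $G(\xi_j,\xi_{j+1})-g(\xi_j)$ and $G(\xi_{j+1},\xi_j)-g(\xi_{j+1})$ are forward and backward martingale differences. Their difference is $2G$ plus a telescoping term. By Doob's inequality, the expected maximal square of the partial sums of $G$ is at most $Ck\|G\|_2^2$. Approximate $V_1$ by gradients, whose partial sums are bounded. ∎

**Proposition 7.2.** *The function $V_0$ is not zero.*

*Proof.* Suppose otherwise, and let $\zeta>0$. There is a function $\phi$ on the states $(a,b)$, equal to the first coordinate of $a$ plus a bounded translation invariant function of $(\omega,a,b)$, whose increments along the chain have $L^2$-norm at most $\zeta$.

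Let $g$ be the absolute value of the next increment at a cut, and zero elsewhere. Define
$$\Xi_L(z)^2=L^{14}\int_{M^\infty(B(z,20L))}\sum_{|k|\le2L^{10}}g^2\circ T^k\,d\mu.$$
By stationarity, $\|\Xi_L(z)\|_2\le CL^{13}\zeta$. All constants below are independent of $\phi$ and $\zeta$.

*Step 1: successful scales.* Let $\phi_L^+(x)$ be the value of $\phi$ at the state of the first deep collision after time $n$. Define $\phi_L^-(x)$ using the last one before $-n$. These depend only on the future and the past, respectively.

Call a collision at a disc in $\mathcal G_{10}$ *typical* if both deep collisions occur within $L^{10}$ steps, neither lies in $\mathcal B_L$, and $\mathsf A\le L^{300}$. Call $(z,L)$ *successful* if:

- (P1) and (P2) hold;
- the collisions in $B(z,20L)$ have measure at most $L^3$;
- the atypical collisions in $M^\infty(B(z,10L)\cap\mathcal G_{10})$ have measure at most $L^{-5}$.

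We claim that success has probability $1-O(L^{-80})$. Discard points with $\mathsf A>L^{300}$, and those meeting $\mathcal B_L$, $Z_L$ or its time reversal within $L^{10}$ steps. Their $\bar\mu$-measure is $O(L^{-90})$. By Markov's inequality, their measure in $B(z,10L)$ is at most $L^{-5}/2$ with the required probability.

Consider a remaining point whose next deep collision is too late. Its next $L^{10}$ collisions include at most $2L^{1/4}$ in $\mathcal G_{10}$. By (P1), they stay in $B(z,20L)$. The first $L^{10}$ images of the set of such points overlap with multiplicity at most $2L^{1/4}$. This set therefore has measure at most $2L^{1/4}L^3/L^{10}$. The same argument applies backward, proving the claim.

Let $L(z)$ be the least dyadic $L\ge L_0$ from which all dyadic scales are successful, where $L_0$ is a large constant. Then $\mathbb P(L(z)\ge L)=O(L^{-80})$.

Call the union of the circuit and path in (P2) the *network* of $(z,L)$. The networks of $(z,L)$ and $(z',L')$ meet when $|z-z'|\le1$ and $L'\in\{L,2L\}$. By (G4), horseshoes at nearby good points lie in the same component of $Q$. Those along the networks with $L\ge L(z)$ thus lie in $Q^\infty$.

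*Step 2: comparison along networks.* By Lemma 6.1, any two deep collisions outside the exceptional sets are both cuts with probability at least $1/2$. By Cauchy–Schwarz, each of
$$|\phi_L^--\phi_L^+|,\qquad|\phi_L^-\circ T-\phi_L^-|,\qquad|\phi_L^--\phi_{L/2}^-|\tag{7.1}$$
has integral $O(\Xi_L(z))$ over the points of $M^\infty(B(z,10L))$ for which the collisions involved are typical.

Let $y$ belong to the network of $(z,L)$, with $L\ge L(z)$. Apply Theorem 4.2 at $y$, with $p=300$, to the indicators of $\{\phi_L^->t\}$ and $\{\phi_L^+>t\}$. Outside a set of levels $t$ of length $O(L\Xi_L)$, we have $\mathcal E\le2/L$. For these levels, either $\{\phi_L^->t\}$ or its complement has measure at most $L^{-1/2}$ in $M^\infty(B(y,\rho))$.

It follows that $\phi_L^-$ is within $O(L\Xi_L)$ of its median there, outside measure $2L^{-1/2}$. The balls about two network points at distance at most $\rho/2$ share a horseshoe, whose collisions have measure at least $c$. Their medians therefore differ by $O(L\Xi_L)$. The last function in (7.1) gives the same comparison between consecutive scales.

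Let $\psi_L(z)$ be the median at a point of the network chosen in a translation covariant way. For $z,z',L,L'$ as above, with $L\ge L(z)$ and $L'\ge L(z')$, chaining gives
$$|\psi_L(z)-\psi_{L'}(z')|\le CL^3\big(\Xi_L(z)+\Xi_{L'}(z')\big).$$

*Step 3: contradiction.* Put $\psi(z)=\psi_{L(z)}(z)$ and $e_1=(1,0)$. Compare $\psi(0)$ and $\psi(e_1)$ by passing through the scale $\max(L(0),L(e_1))$. Cauchy–Schwarz gives
$$\mathbb E|\psi(e_1)-\psi(0)|\le C\sum_{L\text{ dyadic}}L^3\cdot L^{13}\zeta\cdot L^{-40}\le C\zeta.$$

The field $\psi(z)-\langle z,e_1\rangle$ is stationary. An integrable increment of a stationary field has mean zero, as one sees by truncating the field. Hence $\mathbb E(\psi(e_1)-\psi(0))=1$, which is impossible for small $\zeta$. ∎

*Proof of Theorem 1.2.* Apply the invariance principle for stationary ergodic square integrable martingale differences to $V_0$. By Lemma 7.1, the rescaled positions of the cut discs converge to a Brownian motion. Its covariance is scalar by rotation invariance, and nonzero by Proposition 7.2.

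The time between cuts has a finite positive mean, since $\int\tau_0\,d\bar\mu<\infty$. By the ergodic theorem, passing to physical time only multiplies the covariance by a positive constant. By Proposition 6.3, the largest diameter of the first $k$ segments between cuts is $o(\sqrt k)$ almost surely. This proves the invariance principle for a trajectory started at a cut.

For an ergodic system, distributional convergence of asymptotically invariant functionals persists under an absolutely continuous change of the initial probability measure [Zwe]. We may therefore weight the initial segment by its duration. Starting at a uniform time within that segment does not change the limit. The resulting law is the normalized suspension of $\bar\mu|_{Y^\infty}$ under $\tau_0$. By Santaló's formula, this is the law in Definition 1.1. ∎

## 8. Recurrence

That a planar central limit theorem implies recurrence is due to Conze [Con] and Schmidt [Sch]. The functional limit allows a short argument.

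*Proof of Theorem 1.3.* Suppose that, for some $\varepsilon,t_0>0$, the event
$$\{|X(t)|>\varepsilon\text{ for all }t\ge t_0\}$$
has positive probability given $0\in Q^\infty$. The flow seen from the particle is ergodic by Corollary 5.1. Hence the shifted event occurs on a set of times of positive density.

Select such times at spacing at least $t_0$. For large $s$, this gives at least $cs$ points of $X([0,s])$ at mutual distances greater than $\varepsilon$. The $1$-neighborhood of this path thus has area at least $c's$.

For fixed $\eta>0$, Theorem 1.2 shows that the area of its $\eta\sqrt s$-neighborhood, divided by $s$, converges in law to the area of the $\eta$-neighborhood of $\sigma\mathsf B([0,1])$. This area tends to zero with $\eta$, since a planar Brownian path has zero area. We have a contradiction.

Thus $\liminf_{t\to\infty}|X(t)|=0$ almost surely. Stationarity and Fubini's theorem give the assertion for almost every configuration and initial condition. Almost every trajectory then spends infinite time in some set of finite Liouville measure, which excludes wandering sets of positive measure. ∎
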